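\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Return to equilibrium for the interacting Fermi gas]{On the return to equilibrium for the interacting Fermi gas on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
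We consider the infinitely extended gas of fermions on the real line, interacting through an arbitrary smooth pair potential of finite range. At every positive temperature and every chemical potential we prove that the Liouvillean has purely absolutely continuous spectrum, apart from the simple eigenvalue zero. In particular, the gas returns to equilibrium after every local disturbance. No smallness, sign condition, integrability or momentum cutoff is assumed.\par
We also construct the infinite volume dynamics and obtain algebraic decay in time for a dense class of observables.
\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the long time behaviour of an infinite quantum gas at positive temperature. Such a system is said to return to equilibrium if every local disturbance of its thermal state dies out under the Hamiltonian evolution, see Robinson \cite{Ro}. Properties of this kind are standing hypotheses in the algebraic theory of equilibrium states \cite{BR,HKT}. They have been verified for ideal gases and for the XY chain, and for free systems which are perturbed in a bounded region or coupled to a small quantum system, see for instance \cite{Ar2,BFS,BM,JP}. In all these cases the disturbance is carried to infinity by a free dynamics. When the particles interact everywhere this mechanism is not available. To our knowledge the problem has remained open for gases with a two-body potential, even at weak coupling or low density.

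Two earlier results come closest. Ampelogiannis and Doyon \cite{AD} proved that clustering states of quantum lattice systems are ergodic along space-time rays of almost every velocity. The velocity zero, which is the one in question, can be exceptional. Narnhofer and Thirring \cite{NT} discovered that Galilei invariance leads to mixing properties, for fermions whose interaction is cut off in the relative momentum. That approach is suited to the tracial state, which corresponds to infinite temperature and is invariant under boosts. A state of finite temperature is not boost invariant.

Here we solve the problem for the Fermi gas in one space dimension, with the usual Schr\"odinger Hamiltonian. Let $V\in C_c^\infty(\R)$ be real and even. We choose the unit of length so that $\operatorname{supp}V\subset[-1,1]$. Fix $\beta>0$ and $\mu\in\R$. For $L\geq10$ let $\T_L=\R/L\Z$, identified with $[-L/2,L/2)$, and let $\cF_L$ be the antisymmetric Fock space over $L^2(\T_L)$. The Hamiltonian acts on the $n$-particle sector as
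\begin{equation}\label{ham}
H=\sum_{j=1}^n\Big(-\frac12\partial_{x_j}^2-\mu\Big)+\sum_{i<j}V(x_i-x_j).
\end{equation}
The term containing $\mu$ does not affect the evolution of observables which conserve the particle number. By the exclusion principle the kinetic energy grows at least like $n^3/L^2$. Hence $e^{-\beta H}$ is of trace class for all $\beta>0$ and $\mu$, whatever the sign of $V$. We set
\[
\rho_L=\frac{e^{-\beta H}}{\tr e^{-\beta H}},\qquad \omega_L(A)=\tr(\rho_LA),\qquad \tau^L_t(A)=e^{itH}Ae^{-itH}.
\]

Let $\fA$ be the CAR algebra over $L^2(\R)$. For a bounded interval $I$, let $\fA(I)$ be the $C^*$-subalgebra generated by the creation operators $a^*(f)$, $f\in L^2(I)$. The elements of these subalgebras are called local. Each of them acts on $\cF_L$ when $L$ is large. Our result reads as follows.

\begin{theorem}\label{main}
Let $V$, $\beta$ and $\mu$ be as above.

{\rm (i)} The limit $\omega(A)=\lim_{L\to\infty}\omega_L(A)$ exists for every local $A$ and defines a state on $\fA$. We denote by $(\mathcal H,\pi,\Omega)$ its GNS representation and put $\fM=\pi(\fA)''$.

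{\rm (ii)} The vector $\Omega$ is separating for $\fM$. There is a self-adjoint operator $\cL$ on $\mathcal H$, with $\cL\Omega=0$, such that $\tau_t(X)=e^{it\cL}Xe^{-it\cL}$ leaves $\fM$ invariant and
\begin{equation}\label{green}
\lim_{L\to\infty}\omega_L\big(B^*\tau^L_t(A)B'\big)=\big\langle\pi(B)\Omega,\tau_t(\pi(A))\pi(B')\Omega\big\rangle
\end{equation}
for all local $A,B,B'$ and all $t\in\R$.

{\rm (iii)} The spectrum of $\cL$ on the orthogonal complement of $\Omega$ is purely absolutely continuous.
\end{theorem}

The operator $\cL$ is the Liouvillean of the gas, and (iii) is the main assertion. It gives at once the return to equilibrium.

\begin{corollary}\label{return}
For every normal state $\nu$ on $\fM$ and every $X\in\fM$ we have $\nu(\tau_t(X))\to\langle\Omega,X\Omega\rangle$ as $|t|\to\infty$. In particular, for all local $A,B,B'$,
\[
\lim_{|t|\to\infty}\ \lim_{L\to\infty}\omega_L\big(B^*\tau^L_t(A)B'\big)=\omega(B^*B')\,\omega(A).
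\]
\end{corollary}

Indeed, by (iii) and the Riemann--Lebesgue lemma, $e^{it\cL}$ tends weakly to the projection onto $\Omega$. For $Y,Y'$ in the commutant $\fM'$ we therefore have
\[
\langle Y\Omega,\tau_t(X)Y'\Omega\rangle=\langle Y'^*Y\Omega,e^{it\cL}X\Omega\rangle\longrightarrow\langle Y\Omega,Y'\Omega\rangle\langle\Omega,X\Omega\rangle .
\]
Since $\Omega$ is separating, $\fM'\Omega$ is dense. Thus the bounded family $\tau_t(X)$ converges weakly, and hence $\sigma$-weakly, to $\langle\Omega,X\Omega\rangle1$.

\vskip0.3cm
The proof rests on the following observation. A boost of velocity $y/t$ hardly changes a local observable, but after a time $t$ it displaces it by $y$. This is the shearing used in \cite{NT}, and by Marcus \cite{Ma} for horocycle flows. The thermal state cannot be boosted on the whole line at finite cost. However, only an interval of length slightly larger than $t$ influences the observable up to time $t$. On such an interval the state varies smoothly with the velocity on a scale close to $t^{-1/2}$, which is much larger than $1/t$. As a result, correlations at time $t$ are smooth in space on a scale close to $t^{1/2}$.

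To carry this out we need a light cone for \eqref{ham}. The Lieb--Robinson bounds for continuum fermions in \cite{GNRS,HLS} concern smeared interactions, which are not Galilei invariant. We prove instead a bound adapted to the thermal state. It uses a truncation of the kind employed for lattice bosons in \cite{KS}, together with estimates on the momentum distribution which hold at every density.

\section{Statement and proof of the main result}
We first fix the notation. Translations, boosts and gauge transformations are the automorphisms of $\fA$ given by
\[
\sigma_y(a^*(f))=a^*(f(\cdot-y)),\quad \gamma_u(a^*(f))=a^*(e^{iux}f),\quad \vartheta_s(a^*(f))=e^{is}a^*(f).
\]
The maps $\sigma_y$ and $\vartheta_s$ also act on all bounded operators on $\cF_L$, through unitaries which commute with $H$. We write $\Gamma(g)$ for the second quantization of a one-particle unitary $g$, and $N_I$ for the number of particles in $I$. Let $\fP\subset\fA$ be the dense algebra of polynomials in $a(f),a^*(f)$ with $f\in C_c^\infty(\R)$. Constants denoted by $C,c$ never depend on $L$.

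Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be the trace norm and the Hilbert--Schmidt norm. We put $\Omega_L=\rho_L^{1/2}$ and, for bounded operators on $\cF_L$,
\[
\langle B,X\rangle_L=\tr(\Omega_LB^*\Omega_LX),\qquad \nn{X}=\|\Omega_LX\Omega_L\|_1 .
\]
The norm $\nn{\cdot}$ is invariant under $\tau^L_t$, $\sigma_y$ and $\vartheta_s$, and
\begin{equation}\label{norms}
|\langle B,X\rangle_L|\leq\|B\|\,\nn{X},\qquad |\omega_L(X)|\leq\nn{X}\leq\|X\Omega_L\|_2\leq\|X\|.
\end{equation}
We shall deduce Theorem \ref{main}(iii) from the following estimate, which is uniform in the volume.

\begin{theorem}\label{decay}
Let $A,B\in\fP$, $y\in\R$, $n\geq1$ and $\eps>0$. There is a constant $C$ such that
\[
\big|\big\langle B,\tau^L_t\big((\sigma_y-1)^nA\big)\big\rangle_L\big|\leq C|t|^{-n/2+\eps}\qquad\text{for }|t|\geq C,\quad L\geq t^2 .
\]
\end{theorem}

The two theorems follow from four propositions, which are proved in the next sections. The first one concerns the local regularity of the thermal state. For a smooth $n$-particle vector $\Psi$ let $(a(x)\Psi)(x_2,\dots,x_n)=\sqrt n\,\Psi(x,x_2,\dots,x_n)$, and set
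\begin{equation}\label{defQ}
Q_{I,r}(\Psi)=\sum_{k=0}^r\int_I\big\|(N_I+1)^{3/2}\partial_x^ka(x)\Psi\big\|^2dx
=\sum_{k=0}^r\sum_{j=1}^n\int1_I(x_j)N_I^3\,|\partial^k_{x_j}\Psi|^2 .
\end{equation}
When $\Psi$ is replaced by an operator we use the first expression, with the Hilbert--Schmidt norm.

\begin{proposition}\label{promom}
For every integer $r\geq1$ there is $C_r$ such that, for every interval $I\subset\T_L$ with $|I|\geq1$,
\[
\omega_L(N_I^r)\leq C_r|I|^r,\qquad Q_{I,r}(\Omega_L)\leq C_r|I|^7 .
\]
\end{proposition}

The second one provides a local approximation of the dynamics which respects the Galilei transformations
\[
\kappa^u_t=\sigma_{-ut}\,\vartheta_{-u^2t/2}\,\gamma_u .
\]

\begin{proposition}\label{procone}
Let $0<\delta<1$ and $m\geq1$. For every sufficiently large $T$, with $R=T^{1+\delta}$, there is a self-adjoint $\tilde H\in\fA([-3R,3R])$, independent of $L$, such that $\tilde\tau_t(A)=e^{it\tilde H}Ae^{-it\tilde H}$ satisfies
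\begin{equation}\label{cone}
\nn{\tau^L_t(\gamma_uA)-\kappa^u_t(\tilde\tau_tA)}\leq CT^{-m}\|A\|
\end{equation}
for all $A\in\fA([-R/2,R/2])$, $|t|\leq T$, $|u|\leq1$ and $L\geq20R$. The constant depends only on $V,\beta,\mu,\delta,m$.
\end{proposition}

The third one describes the effect of a local boost on the state. For $1\leq j\leq5$ let $\chi_j$ be a fixed smooth function of $x/R$, with values in $[0,1]$, equal to $1$ for $|x|\leq jR$ and to $0$ for $|x|\geq(j+1)R$. Put $\xi(x)=x\chi_4(x)$ and $U_u=\Gamma(e^{iu\xi})$. Then $\gamma_u(B)=U_uBU_u^*$ for $B\in\fA([-4R,4R])$.

\begin{proposition}\label{proboost}
Let $\delta>0$, $R\geq1$ and $L\geq20R$. There is a smooth map $\Theta$ from $\R$ to the Hilbert--Schmidt operators on $\cF_L$ such that, for all $u\in\R$ and $m,k\geq0$,
\[
\|\Theta(u)-U_u^*\Omega_LU_u\|_2\leq C_mR^{-m},\qquad\|\Theta^{(k)}(u)\|_2\leq C\,k!\,R^{k(1+\delta)/2},
\]
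with constants independent of $R$.
\end{proposition}

The last one expresses the absence of phase coexistence.

\begin{proposition}\label{proerg}
Theorem \ref{main}{\rm(i)} holds. The state $\omega$ is translation invariant, and the only vectors of $\mathcal H$ fixed by all the unitaries $\mathcal V_y:\pi(A)\Omega\mapsto\pi(\sigma_yA)\Omega$ are the multiples of $\Omega$.
\end{proposition}

We take these statements for granted in the rest of this section.

\begin{proof}[Proof of Theorem \ref{decay}]
By linearity we may assume that $\vartheta_sA=e^{iqs}A$ for some integer $q$. Let $T=|t|$, $R=T^{1+\delta}$ and $m=n$, where $\delta$ is small. Set $F(z)=\langle B,\tau^L_t(\sigma_zA)\rangle_L$ for $|z|\leq n|y|$. We have to estimate the $n$-th difference of $F$ with step $y$.

Put $u=z/t$. We write \eqref{cone} for the observable $\gamma_{-u}A$ and apply $\sigma_z\vartheta_{z^2/2t}$ inside the norm. This gives
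\[
\nn{e^{iqz^2/2t}\,\tau^L_t(\sigma_zA)-U_u\,\tilde\tau_t(\gamma_{-u}A)\,U_u^*}\leq CT^{-n}.
\]
By \eqref{norms}, the cyclicity of the trace and Proposition \ref{proboost},
\[
F(z)=e^{-iqz^2/2t}\,\Phi(z/t)+O(T^{-n}),
\]
where
\[
\Phi(u)=\tr\big(\Theta(u)\,\gamma_{-u}(B^*)\,\Theta(u)\,\tilde\tau_t(\gamma_{-u}A)\big).
\]
The maps $u\mapsto\gamma_{-u}A$ and $u\mapsto\gamma_{-u}(B^*)$ are smooth in norm, with bounded derivatives, and $\tilde\tau_t$ is an isometry independent of $u$. Hence $|\Phi^{(k)}|\leq C_kT^{k(1+\delta)^2/2}$. For bounded $z$, the $k$-th derivative of $e^{-iqz^2/2t}$ is $O(T^{-k/2})$. The $n$-th derivative in $z$ of the product $e^{-iqz^2/2t}\Phi(z/t)$ is therefore $O(T^{n(1+\delta)^2/2-n})$, and so is its $n$-th difference. It remains to choose $\delta$ small enough.
\end{proof}

To pass to ordinary expectations we use the following lemma.

\begin{lemma}\label{compare}
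Let $B,B'\in\fP$ and $\eps>0$. For large $L$ we have $\|[H,B]\Omega_L\|_2\leq C$ and, for every bounded operator $X$ on $\cF_L$,
\begin{equation}\label{comp}
|\omega_L(B^*XB')|\leq\eps\|X\|+C_\eps\nn{X}.
\end{equation}
\end{lemma}

\begin{proof}
The commutator of $B$ with the one-body part of $H$ belongs to $\fP$. In the commutator with the interaction, only pairs of particles in a fixed interval $I$ contribute. Their energy is bounded by $CN_I^2$, and each monomial of $B$ shifts $N_I$ by a fixed integer. The first claim thus follows from Proposition \ref{promom}.

Let $p_s$ be the centred Gaussian density of variance $s$, and $B_s=\int p_s(t)\tau^L_t(B)\,dt$. By the first claim, $\|(B_s-B)\Omega_L\|_2\leq C\sqrt s$. Comparing matrix elements in an eigenbasis of $H$, we find $B_s\Omega_L=\Omega_L\check B_s$ with
\[
\check B_s=\int p_s(t+i\beta/2)\tau^L_t(B)\,dt,\qquad\|\check B_s\|\leq e^{\beta^2/8s}\|B\|.
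\]
The same holds for $B'$. Consequently
\[
\omega_L(B^*XB')=\tr\big((B\Omega_L)^*XB'\Omega_L\big)=\tr\big(\check B_s^*\,\Omega_LX\Omega_L\,\check B'_s\big)+O(\sqrt s\,\|X\|),
\]
and we take $s$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is contained in Proposition \ref{proerg}.

Let us prove (ii). We use Proposition \ref{procone} with $\delta=1/2$, $m=1$, $u=0$, and write $\tilde\tau^T_t$ to display the parameter $T$. For fixed $t$ and $A\in\fP$ let $D=\tilde\tau^T_t(A)-\tau^L_t(A)$. Then
\[
\|D\Omega_L\|_2^2=\omega_L\big(\tilde\tau^T_t(A^*A)-\tau^L_t(A^*A)\big)-2\operatorname{Re}\omega_L\big(A^*\tau^L_{-t}(D)\big).
\]
By \eqref{norms}, \eqref{cone} and \eqref{comp},
\[
\lim_{T\to\infty}\limsup_{L\to\infty}\|D\Omega_L\|_2=0 .
\]
It follows that $\pi(\tilde\tau^T_tA)\Omega$ is Cauchy as $T\to\infty$. Its limit $\psi_t(A)$ satisfies $\psi_0(A)=\pi(A)\Omega$ and
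\[
\langle\psi_s(B),\psi_t(A)\rangle=\lim_{L\to\infty}\omega_L\big(B^*\tau^L_{t-s}(A)\big),\qquad A,B\in\fP .
\]
Thus $\mathcal U_t\pi(A)\Omega=\psi_t(A)$ defines isometries with $\mathcal U_0=1$ and $\mathcal U_s^*\mathcal U_t=\mathcal U_{t-s}$, that is, a unitary group. It fixes $\Omega$, and it is strongly continuous by the first claim of Lemma \ref{compare}. We write $\mathcal U_t=e^{it\cL}$.

Letting $L\to\infty$ in \eqref{comp} and using \eqref{norms}, we get
\[
|\langle\pi(B)\Omega,X\pi(B')\Omega\rangle|\leq\eps\|X\|+C_\eps\|X\Omega\|
\]
whenever $X$ represents a local observable. (The representation $\pi$ is isometric because $\fA$ is simple.) By Kaplansky's density theorem the inequality extends to $X\in\fM$. Hence $X\Omega=0$ implies $X=0$, and $\Omega$ is separating.

The bounded family $\pi(\tilde\tau^T_tA)$ converges on $\Omega$, hence on the dense set $\fM'\Omega$. It therefore has a strong limit $X_t(A)\in\fM$. Since $\tilde\tau^T_t$ is multiplicative, $X_t(A)\mathcal U_t\pi(B)\Omega=\mathcal U_t\pi(AB)\Omega$, so that $X_t(A)=\mathcal U_t\pi(A)\mathcal U_t^*$. This proves the invariance of $\fM$. Formula \eqref{green} follows from \eqref{cone} and \eqref{comp} for elements of $\fP$, and by norm approximation for all local elements.

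We turn to (iii). Let $A'=(\sigma_y-1)^2A$ with $A\in\fP$, and define the positive measure $\nu_L$ by $\omega_L(A'^*\tau^L_t(A'))=\int e^{itE}d\nu_L(E)$. By \eqref{green} and L\'evy's continuity theorem, $\nu_L$ converges weakly to the spectral measure $\nu$ of $\cL$ in the vector $\pi(A')\Omega$. Expanding in an eigenbasis of $H$, we see that
\[
\langle A',\tau^L_t(A')\rangle_L=\int e^{itE-\beta E/2}d\nu_L,\qquad\int e^{-\beta E}d\nu_L=\omega_L(A'A'^*)\leq\|A'\|^2 .
\]
The second relation gives the uniform integrability needed to pass to the limit in the first. By Theorem \ref{decay}, the Fourier transform of the finite measure $e^{-\beta E/2}d\nu$ is then $O(|t|^{-3/4})$. It is thus square integrable, and $\nu$ is absolutely continuous.

The absolutely continuous subspace of $\cL$ therefore contains all the vectors $(\mathcal V_y-1)^2\pi(A)\Omega$. If $\psi$ is orthogonal to them, then $(\mathcal V_y-1)^2\psi=0$ for all $y$. Since $\mathcal V_y$ is normal, $\mathcal V_y\psi=\psi$. By Proposition \ref{proerg}, $\psi$ is a multiple of $\Omega$.
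\end{proof}

\section{Proof of Proposition \ref{promom}}
Consider the function $\phi(x)=a(x)\Omega_L$, with values in the Hilbert--Schmidt operators. We shall derive an elliptic equation for it and close the resulting estimate by the exclusion principle.

For fixed $L$ all the quantities below are finite. Indeed, multiplication by the $n$-particle interaction has norm $O(n^2)$ on every Sobolev space. The eigenvalue equation then bounds each Sobolev norm of a normalized eigenfunction by a polynomial in $n$ and in the eigenvalue, and such polynomials are summable against the Gibbs weights. By translation invariance,
\[
S_r=\|\phi(x)\|_2^2+\|\phi^{(r)}(x)\|_2^2
\]
does not depend on $x$. We claim that $S_r\leq C_r$ for every $r\geq2$.

Let $J=[-1,2]$, and consider the form $\int_J(|f|^2+|f^{(r)}|^2)$ on $H^r(J)$. Split $J$ into $l$ equal pieces. If $f$ is orthogonal to the piecewise polynomials of degree $<r$, then $\|f\|\leq Cl^{-r}\|f^{(r)}\|$. By the min-max principle, the $l$-th eigenvalue of the form is at least $cl^{2r}$. On antisymmetric functions on $J^n$, the sum of the forms in the $n$ variables is therefore at least $cn^{2r+1}$. We apply this after fixing the set of particles which lie in $J$ and the positions of the others, and obtain
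\begin{equation}\label{pauli}
\omega_L(N_J^{2r+1})\leq C\int_J\big(\|\phi\|_2^2+\|\phi^{(r)}\|_2^2\big)dx\leq CS_r .
\end{equation}

Let $\cL_L=[H,\,\cdot\,]$, a self-adjoint operator on the Hilbert--Schmidt class. Let $n_V(x)$ denote multiplication by $\sum_jV(x-x_j)$. Commuting $a(x)$ with $H$ gives
\[
\Big(\cL_L-\frac12\partial_x^2-\mu\Big)\phi=-\psi,\qquad\psi(x)=n_V(x)\phi(x).
\]
Denote by $\phi_p,\psi_p$ the Fourier coefficients in the orthonormal basis $e_p=L^{-1/2}e^{ipx}$, $p\in2\pi\Z/L$. Then $\phi_p=a(e_p)\Omega_L$, so $\|\phi_p\|_2\leq1$. If $\Psi_i$ are the eigenvectors of $H$, with eigenvalues $E_i$ and Gibbs weights $w_i$, then
\[
\|1_{\{\cL_L\leq-E\}}\phi_p\|_2^2=\sum_{E_i-E_j\leq-E}w_j|\langle\Psi_i,a(e_p)\Psi_j\rangle|^2\leq e^{-\beta E}\sum_iw_i\|a^*(e_p)\Psi_i\|^2\leq e^{-\beta E}.
\]
Take $E=p^2/4$ and suppose that $p^2\geq1+8|\mu|$. On the complementary spectral subspace we have $\cL_L+p^2/2-\mu\geq p^2/8$. Hence
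\[
\|\phi_p\|_2^2\leq e^{-\beta p^2/4}+64p^{-4}\|\psi_p\|_2^2 .
\]
We multiply by $(1+p^{2r})/L$ and sum, using $\|\phi_p\|_2\leq1$ for the remaining $p$. For $x\in[0,1]$, each $x$-derivative of $n_V(x)$ is bounded in modulus by a multiple of $N_J$. Parseval's identity, translation invariance and the Leibniz formula give
\begin{equation}\label{boot}
S_r\leq C+C\int_0^1\|\psi^{(r-2)}\|_2^2\,dx\leq C+C\sum_{k=0}^{r-2}\int_0^1\|N_J\phi^{(k)}\|_2^2\,dx .
\end{equation}

We now use the standard interpolation inequality
\begin{equation}\label{interp}
\lambda^{2(r-k)}\int_I\|f^{(k)}\|^2\leq C_r\int_I\big(\|f^{(r)}\|^2+\lambda^{2r}\|f\|^2\big),
\end{equation}
valid for Hilbert space valued $f$, $0\leq k\leq r$, $\lambda\geq1$ and $|I|\geq1$. We apply it on each eigenspace of $N_J$, with $I=[0,1]$ and $\lambda=\Lambda(1+N_J)^{1/2}$, $\Lambda\geq1$. For $k\leq r-2$ we have $\lambda^{2(r-k)}\geq\Lambda^4N_J^2$. Moreover
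\[
\int_0^1\|(1+N_J)^{r/2}\phi\|_2^2\,dx=\omega_L(N_{[0,1]}N_J^r)\leq\omega_L(N_J^{r+1}).
\]
Thus \eqref{boot}, H\"older's inequality and \eqref{pauli} yield
\[
S_r\leq C+C\Lambda^{-4}S_r+C\Lambda^{2r-4}S_r^{(r+1)/(2r+1)} .
\]
Choose $\Lambda$ so that $C\Lambda^{-4}\leq1/2$. Since $S_r$ is finite and the last exponent is less than $1$, the claim follows.

By \eqref{pauli}, all the moments of $N_J$ are bounded. Covering $I$ by translates of $J$ we get the first estimate of the proposition. For the second, let $1\leq k\leq r$. We apply \eqref{interp} with $2k$ in place of $r$ and $\lambda=(N_I+1)^{3/2k}$, which gives
\[
\int_I\|(N_I+1)^{3/2}\phi^{(k)}\|_2^2\,dx\leq C|I|S_{2k}+C\omega_L(N_I^7)\leq C|I|^7 .
\]
The term $k=0$ in \eqref{defQ} equals $\omega_L(N_I^4)$. \qed

\section{Proof of Proposition \ref{procone}}
We obtain $\tilde H$ by localizing $H$ in space and projecting it on a lattice of mesh $1/K$, where $K=T^{\delta/4}$. The integer $r\geq2$ will be chosen at the end.

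\subsection*{The truncated Hamiltonian}
By a theorem of Daubechies \cite{Dau}, there is a real $\varphi\in C^r_c(\R)$ whose integer translates are orthonormal and reproduce the polynomials of degree $<r$. Let $P$ be the orthogonal projection onto the span of the functions $\varphi_i(x)=K^{1/2}\varphi(Kx-i)$, $i\in\Z$. For large $T$ their supports have length less than $1/2$. Local polynomial approximation gives the usual estimate
\begin{equation}\label{approx}
\|(1-P)f\|_{H^k(J)}\leq CK^{k-l}\|f\|_{H^l(J+[-1,1])},\qquad0\leq k\leq l\leq r,
\end{equation}
for every interval $J$.

For $j=1,3$ let $H_j$ be the Hamiltonian with one-body and two-body terms
\[
h_j=-\tfrac12\partial_x\chi_j\partial_x-\mu\chi_j,\qquad v_j(x,x')=\chi_j(x)\chi_j(x')V(x-x').
\]
The difference $H-H_j$ commutes with $a(f)$ and $a^*(f)$ if $f\in C^2$ is supported in $[-jR+1,jR-1]$. We define $\tilde H$ as the Hamiltonian with one-body and two-body terms $Ph_1P$ and $P_2v_1P_2$, where $P_2=P\otimes P$. It is an even polynomial in finitely many $a(\varphi_i),a^*(\varphi_i)$, and belongs to $\fA([-2R-1,2R+1])$.

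Put $W=H_1-\tilde H$, $W'=H_3-H_1$ and $I=[-5R,5R]$. We claim that
\begin{equation}\label{Wbound}
\|W\Psi\|^2\leq CK^{4-2r}Q_{I,r}(\Psi),\qquad\|W'\Psi\|^2\leq CQ_{I,r}(\Psi).
\end{equation}
The one-body term of $W$ is $b=(1-P)h_1+Ph_1(1-P)$. The function $bf$ is supported in $I$, and $\|bf\|\leq CK^{2-r}\|f\|_{H^r(I)}$ by \eqref{approx}. Let $b^{(j)}$ denote its action on $x_j$. At each configuration at most $N_I$ of the numbers $b^{(j)}\Psi$ are nonzero, so that
\[
\Big|\sum_jb^{(j)}\Psi\Big|^2\leq N_I\sum_j|b^{(j)}\Psi|^2 .
\]
In the $j$-th term we integrate first over $x_j\in I$, where $N_I$ is constant. This gives the required bound.

The two-body term of $W$ is $b_2=(1-P_2)v_1+P_2v_1(1-P_2)$. Since $1-P_2=(1-P)\otimes1+P\otimes(1-P)$, the function $b_2f$ is supported in $I^2$ and
\[
\|b_2f\|^2\leq CK^{-2r}\sum_{k=0}^r\big(\|\partial_x^kf\|^2_{L^2(I^2)}+\|\partial_{x'}^kf\|_{L^2(I^2)}^2\big).
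\]
We argue as before. The Cauchy--Schwarz inequality now costs $N_I^2$, and the sum over the undifferentiated particle costs another factor $N_I$. The estimate of $W'$ is the same, without the gain in $K$. This proves \eqref{Wbound}.

\subsection*{Propagation on the lattice}
By density we may assume that $A\in\fP$, with test functions supported in $[-R/2,R/2]$. Then $A_s=\tilde\tau_s(A)$ stays in the finite dimensional CAR algebra generated by finitely many $C^r$ functions supported in $[-2R-1,2R+1]$.

Per unit length, $\tilde H$ contains $O(K)$ quadratic monomials with coefficients $O(K^2)$, and $O(K^2)$ quartic monomials with coefficients $O(1)$. Hence $\tilde H=\sum_{z\in\Z}\Phi_z$, with $O(R)$ nonzero terms, where $\Phi_z\in\fA([z-3,z+3])$ is even and self-adjoint and $\|\Phi_z\|\leq\Lambda:=CK^3$.

We recall the argument of Lieb and Robinson \cite{LR}. Even elements commute with all elements of disjoint support. By the Jacobi identity, the functions $c_z(s)=\|[\tilde\tau_{\pm s}(\Phi_z),A]\|$ therefore satisfy
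\[
c_z(s)\leq c_z(0)+2\Lambda\sum_{|z'-z|\leq6}\int_0^sc_{z'}(s')\,ds',\qquad s\geq0 .
\]
For $|z|>R-5$ we can iterate this $l=\lfloor R/20\rfloor$ times without meeting a nonzero initial value. For $s\leq T$ we get
\[
c_z(s)\leq2\Lambda\|A\|\frac{(26\Lambda T)^l}{l!}\leq Ce^{-cR}\|A\|,
\]
because $\Lambda T=CT^{1+3\delta/4}=o(R)$. Let $\hat A_s$ be the evolution of $A$ under $\sum_{|z|\leq R-5}\Phi_z$. It is supported in $[-R+2,R-2]$, and by Duhamel's formula
\begin{equation}\label{LRb}
\|A_s-\hat A_s\|\leq Ce^{-cR}\|A\|,\qquad|s|\leq T .
\end{equation}

Since $[H-H_3,A_s]=0$ and $[W',\hat A_s]=0$, we have
\begin{equation}\label{split}
[H-\tilde H,A_s]=[W,A_s]+[W',A_s-\hat A_s].
\end{equation}
Here and below commutators are taken on vectors with finitely many particles and components of Sobolev class $H^2$. This space is preserved by $A_s$ and $\hat A_s$.

\subsection*{The moving frame}
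Let $G_s=\Gamma(g_s)$, where
\[
(g_sf)(x)=e^{iu\xi(x)+iu^2s/2}f(x+us).
\]
For $|s|\leq T$ and $f$ supported in $[-2R-1,2R+1]$, we have $\xi(x)=x$ on the support of $g_sf$. Thus
\[
Y_s:=\kappa^u_s(A_s)=G_sA_sG_s^* .
\]
For such $f$ of class $C^2$, a direct computation gives $\partial_sg_sf=i(hg_s-g_sh)f$, where $h=-\frac12\partial_x^2-\mu$. Moreover $G_s$ commutes with the interaction, being the product of a translation and a multiplication operator. The Leibniz rule then gives
\[
\dot Y_s-i[H,Y_s]=-iG_s[H-\tilde H,A_s]G_s^*,\qquad Y_0=\gamma_uA .
\]
We integrate $\frac{d}{ds}\tau^L_{t-s}(Y_s)$ between eigenvectors of $H$, and multiply by $\Omega_L$ on both sides. This yields
\[
\nn{Y_t-\tau^L_t(\gamma_uA)}\leq T\sup_{|s|\leq T}\big\|\Omega_LG_s[H-\tilde H,A_s]G_s^*\Omega_L\big\|_1 .
\]
Since $W$ is symmetric, $\|\Omega_LG_s[W,A_s]G_s^*\Omega_L\|_1\leq2\|A_s\|\,\|WG_s^*\Omega_L\|_2$, and similarly for the second term in \eqref{split}. The derivatives of $u\xi$ are bounded uniformly in $R$. Proposition \ref{promom}, applied to a translate of $I$, therefore gives $Q_{I,r}(G_s^*\Omega_L)\leq CR^7$. With \eqref{Wbound} and \eqref{LRb} we conclude that
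\[
\nn{Y_t-\tau^L_t(\gamma_uA)}\leq C_r\,TR^{7/2}\big(K^{2-r}+e^{-cR}\big)\|A\|.
\]
The power of $R$ does not depend on $r$. For $r$ large the right-hand side is at most $CT^{-m}\|A\|$. \qed

\section{Proof of Proposition \ref{proboost}}
We have $U_u=e^{iuX}$, where $X=\sum_j\xi(x_j)$. We first modify $X$ on configurations with too many particles. Let $M=R^{1+\delta}$ and $\mathcal N=\sum_j\chi_5(x_j)^2$. Choose a smooth function $\eta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\[
X'=X\,\eta(\mathcal N/M),\qquad\Theta(u)=e^{-iuX'}\Omega_Le^{iuX'} .
\]
Since $X'=X$ where $\mathcal N\leq M$, Markov's inequality and Proposition \ref{promom} give, for every $r$,
\[
\|\Theta(u)-U_u^*\Omega_LU_u\|_2\leq4\,\omega_L(1_{\{\mathcal N>M\}})^{1/2}\leq C_r(R/M)^{r/2}.
\]
This is the first estimate.

With gradients taken in all the particle positions, we have
\[
|X|\leq5R\,\mathcal N,\qquad|\nabla X|^2\leq C\mathcal N,\qquad|\nabla\mathcal N|^2\leq CR^{-2}\mathcal N .
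\]
Hence $X'$ is bounded and $|\nabla X'|^2\leq CM$. We now use the exponential conjugation familiar from heat kernel bounds \cite{Dav}. For real $\lambda$, the operator $H_\lambda=e^{\lambda X'}He^{-\lambda X'}$ satisfies
\[
\operatorname{Re}\langle\Psi,H_\lambda\Psi\rangle=\langle\Psi,H\Psi\rangle-\frac{\lambda^2}2\big\||\nabla X'|\Psi\big\|^2\geq\langle\Psi,(H-C\lambda^2M)\Psi\rangle .
\]

Fix a particle number, and let $E_1\leq E_2\leq\dots$ be the eigenvalues of $H$ in that sector. Let $s_1\geq s_2\geq\dots$ be the singular values of $e^{-\beta H_\lambda/2}$ there. On the $k$-th exterior power of the sector, the sum of $k$ copies of $H_\lambda$ has real part at least $\sum_{i\leq k}(E_i-C\lambda^2M)$. Therefore
\[
\prod_{i\leq k}s_i=\big\|{\textstyle\bigwedge^k}e^{-\beta H_\lambda/2}\big\|\leq\prod_{i\leq k}e^{-\beta(E_i-C\lambda^2M)/2},\qquad k\geq1 .
\]
For decreasing nonnegative sequences, inequalities between all partial products imply the same inequalities between the partial sums of squares. (This fact, and the matrix version of the present argument, can be found in \cite[Chapters II and IX]{Bh}.) Summing over the sectors and dividing by $\tr e^{-\beta H}$, we obtain
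\[
\|e^{\lambda X'}\Omega_Le^{-\lambda X'}\|_2\leq e^{C\lambda^2M},\qquad\lambda\in\R .
\]

The operator $\mathcal X=[X',\,\cdot\,]$ is bounded and self-adjoint on the Hilbert--Schmidt class, and $\Theta(u)=e^{-iu\mathcal X}\Omega_L$. By the spectral theorem, for $\lambda>0$,
\[
\|\Theta^{(k)}(u)\|_2=\|\mathcal X^k\Omega_L\|_2\leq k!\,\lambda^{-k}\big(\|e^{\lambda\mathcal X}\Omega_L\|_2+\|e^{-\lambda\mathcal X}\Omega_L\|_2\big)\leq2\,k!\,\lambda^{-k}e^{C\lambda^2M}.
\]
The choice $\lambda=M^{-1/2}$ gives the second estimate. \qed

\section{Proof of Proposition \ref{proerg}}
We use the classical principle that a domain wall has bounded energy in one dimension, in its relative entropy form, cf.\ \cite{Ar1,FP}. We apply it to the symmetry which exchanges two independent copies of the gas.

Since $\fA$ is separable, every sequence of lengths tending to infinity has a subsequence along which $\omega_L$ converges on all local observables. Let $\omega$ and $\omega'$ be two such limits. They are translation invariant and vanish on odd elements. Let $A$ be local and self-adjoint, with $\|A\|\leq1$, and put
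\[
M^+_\ell=\frac1\ell\int_\ell^{2\ell}\sigma_y(A)\,dy,\qquad M^-_\ell=\frac1\ell\int_{-2\ell}^{-\ell}\sigma_y(A)\,dy .
\]
In the GNS space of $\omega$, the mean ergodic theorem shows that both vectors $\pi(M_\ell^\pm)\Omega$ converge to the projection of $\pi(A)\Omega$ onto the translation invariant vectors. In particular
\begin{equation}\label{met}
\omega\big((M_\ell^+-M_\ell^-)^2\big)\to0\qquad(\ell\to\infty).
\end{equation}
It suffices to prove, separately for odd and for even $A$, that
\begin{equation}\label{goal}
\omega(A)=\omega'(A),\qquad\omega\big((M^-_\ell-\omega(A))^2\big)\to0 .
\end{equation}
If $A$ is odd, its distant translates anticommute. Then $\|(M_\ell^-)^2\|\leq C/\ell$, and \eqref{goal} follows.

Let $A$ be even. Identify $\cF_L\otimes\cF_{L'}$ with the Fock space over $L^2(\T_L)\oplus L^2(\T_{L'})$. The product $\nu=\omega_L\otimes\omega_{L'}$ is the Gibbs state of the sum $\mathbf H$ of the two Hamiltonians. Choose a smooth function $\theta$ equal to $\pi/2$ on $[1,3\ell]$ and to $0$ outside $[0,3\ell+1]$, with $|\theta'|\leq C$. For large $L,L'$ define
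\[
O(f_1,f_2)=(f_1\cos\theta-f_2\sin\theta,\ f_1\sin\theta+f_2\cos\theta),\qquad\Sigma=\Gamma(O).
\]
The state $\nu'=\nu(\Sigma\,\cdot\,\Sigma^*)$ has the same von Neumann entropy as $\nu$. Its relative entropy is therefore
\[
S(\nu'|\nu)=\beta\,\nu(\Sigma\mathbf H\Sigma^*-\mathbf H).
\]

The one-body part of $\Sigma\mathbf H\Sigma^*-\mathbf H$ consists of $\frac12\theta'^2$ and of terms which move a particle from one copy to the other. The latter have zero expectation in $\nu$. The interaction of two particles at $x,x'$ is $V(x-x')$ times the projection onto states in which they belong to the same copy. It is unchanged by $O\otimes O$ when $\theta(x)=\theta(x')\in\{0,\pi/2\}$. Its change is thus bounded, and vanishes unless both points lie in $[-1,2]\cup[3\ell-1,3\ell+2]$. By Proposition \ref{promom},
\[
S(\nu'|\nu)\leq C_0,
\]
with $C_0$ independent of $\ell,L,L'$.

Let $D=(M^+_\ell-M^-_\ell)\otimes1$. For large $\ell$ we have $\Sigma D\Sigma^*=1\otimes M^+_\ell-M^-_\ell\otimes1$, so that
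\[
\nu'(D^2)\geq\omega_L\big((M^-_\ell-\omega_L(A))^2\big)+\big(\omega_L(A)-\omega_{L'}(A)\big)^2 .
\]
The Gibbs variational principle and the Golden--Thompson inequality give $\nu'(Y)\leq S(\nu'|\nu)+\log\nu(e^Y)$ for bounded self-adjoint $Y$. We take $Y=\lambda D^2$ with $\lambda>0$. Since $0\leq D^2\leq4$, we have $e^Y\leq1+e^{4\lambda}D^2$. Letting $L,L'\to\infty$ along the two subsequences, we find
\[
\omega\big((M^-_\ell-\omega(A))^2\big)+\big(\omega(A)-\omega'(A)\big)^2\leq\frac{C_0}\lambda+\frac{e^{4\lambda}}{\lambda}\,\omega\big((M^+_\ell-M^-_\ell)^2\big).
\]
We let $\ell\to\infty$, using \eqref{met}, and then $\lambda\to\infty$. This proves \eqref{goal}. \qed

\section{Examples and remarks}
We give two examples, concerning the exponent in Theorem \ref{decay} and the role of the boosts.

\begin{example}\rm
Let $V=0$, $A=B=a^*(f)$ and $e(p)=p^2/2-\mu$. As $L\to\infty$, the correlation in Theorem \ref{decay} tends to
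\[
\frac1{2\pi}\int_\R\frac{e^{ite(p)}}{2\cosh(\beta e(p)/2)}\,(e^{-ipy}-1)^n\,|\hat f(p)|^2\,dp .
\]
If $n$ is even, $y\neq0$ and $\hat f(0)\neq0$, stationary phase shows that this has exact order $|t|^{-(n+1)/2}$. The gain of $|t|^{-1/2}$ for each difference therefore cannot be improved.
\end{example}

\begin{example}\rm
Consider fermions on $\Z$ with no hopping and with Hamiltonian $\sum_x(n_xn_{x+1}-\mu n_x)$, where $n_x$ are the occupation numbers. This system is translation invariant, has a finite speed of propagation, and has a unique equilibrium state, which clusters exponentially. Yet every $n_x$ is conserved, so it does not return to equilibrium. A light cone and spatial ergodicity alone do not imply Corollary \ref{return}.
\end{example}

\begin{remark}\rm
For $u=0$, Proposition \ref{procone} is an almost linear light cone for the Hamiltonian \eqref{ham}, with no ultraviolet regularization. The error is measured in the thermal state. In this respect the statement is weaker than the operator norm bounds obtained in \cite{GNRS,HLS} for regularized interactions.
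\end{remark}

\begin{remark}\rm
Theorem \ref{decay} gives a rate only for differences of translates, and for the symmetrized correlation. We do not claim a rate in Corollary \ref{return}.

The restriction to one dimension is essential for our argument. In dimension $d$ the region to be boosted contains at least of order $|t|^d$ particles. The small parameter $|t|^{-1/2}$ is then replaced by $|t|^{d/2-1}$, which does not tend to zero for $d\geq2$. The return to equilibrium in higher dimensions is not settled here.
\end{remark}

\end{document}
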